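\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\e}{\epsilon}
\newcommand{\hhat}{{\hat h}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sign}{\operatorname{Sign}}
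\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[The rotation number of an EDS]{The Rotation Number of an Elliptic Divisibility Sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Silverman and Stephens showed that the signs of an elliptic
divisibility sequence~$(W_n)$ are governed by an irrational
number~$\beta$. We prove that the irrationality exponent of~$\beta$ is
at most~$5$, and at most~$3$ in the presence of complex multiplication.
This comes from a lower bound for linear forms in elliptic logarithms
whose exponent does not depend on the curve or the points. As an
application, we show that the nontorsion rational points on an elliptic
curve~$E/\QQ$ of rank~$r$ satisfy $|x(Q)|\ll\hhat(Q)^{2r+2+\e}$, and
$|x(Q)|\ll\hhat(Q)^{r+1+\e}$ if~$E$ has complex multiplication. The
exponent predicted by Lang is~$r+\e$.
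\end{abstract}

\maketitle

\section*{Introduction}

A sequence of integers~$(W_n)$ is a \emph{divisibility sequence} if
$W_m$ divides~$W_n$ whenever~$m$ divides~$n$. We are concerned with
the nonlinear ones introduced by Ward~\cite{Ward}.

\begin{definition}
An \emph{elliptic divisibility sequence} (EDS) is a divisibility
sequence with $W_0=0$, $W_1=1$ and
\[
  W_{m+n}W_{m-n}=W_{m+1}W_{m-1}W_n^2-W_{n+1}W_{n-1}W_m^2
  \qquad(m\ge n\ge1).
\]
Apart from some singular cases, an EDS consists of the values of the
division polynomials of an elliptic curve~$E/\QQ$ at a
point~$P\in E(\QQ)$. We call the EDS \emph{nondegenerate} if it arises
in this way from a point of infinite order.
\end{definition}

Silverman and Stephens~\cite{SS} attach an irrational number~$\beta$ to
a nondegenerate EDS and express the sign of~$W_n$ in terms
of~$\lfloor n\beta\rfloor$. We call~$\beta$ the \emph{rotation number}
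of the sequence. (See Section~\ref{section:prelim}.)

\begin{example}
The point $(0,0)$ on $y^2+y=x^3-x$ gives the sequence
\[
  1,\,1,\,-1,\,1,\,2,\,-1,\,-3,\,-5,\,7,\,-4,\,-23,\,29,\,59,\dots,
\]
whose rotation number is $0.310541358720\dots$.
\end{example}

The sign formula turns questions about~$(W_n)$ into questions about
rational approximations to~$\beta$. These decide how evenly the signs
are distributed and how far a term can fall below its expected size.

Up to a rational factor, $\beta$ is the quotient of an elliptic
logarithm by a period. Lang~\cite{Lang} conjectured that logarithms of
algebraic points obey the same approximation inequalities as almost all
numbers, which predicts that~$\beta$ has irrationality exponent~$2$.
The exponent is known to be finite by work of Ably~\cite{Ably} for
curves with complex multiplication (CM) and of David and
Hirata-Kohno~\cite{DH} in general. Their bounds are effective, but they
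are very large and grow with the heights of~$E$ and~$P$. Our first
theorem is a bound that holds for all sequences.

\begin{theorem}
\label{theorem:intro:EDS}
Let $(W_n)$ be a nondegenerate EDS with rotation number~$\beta$. Put
$\kappa=2$ if its curve has CM and $\kappa=4$ otherwise. Let $\e>0$.
\begin{enumerate}
\item[(a)] For all integers $p$ and $n\ge1$ we have
$|\beta-p/n|\gg n^{-\kappa-1-\e}$.
\item[(b)] We have $\sum_{n\le N}\sign(W_n)\ll N^{1-1/\kappa+\e}$.
\item[(c)] There is a real number~$h$, independent of~$\e$, such that
\[
  n^{-\kappa-\e}e^{hn^2}\ll|W_n|\ll e^{hn^2}.
\]
\end{enumerate}
The implied constants depend on the sequence and on~$\e$.
\end{theorem}

The same problem for the whole Mordell--Weil group asks for the true
strength of Siegel's theorem. That theorem gives
$|x(Q)|\ll\exp(\e\hhat(Q))$, where~$\hhat$ is the logarithmic canonical
height. If $E(\QQ)$ has rank~$r\ge1$, the box principle produces
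infinitely many points with $|x(Q)|\gg\hhat(Q)^r$, and Lang's
conjecture predicts that $|x(Q)|\ll\hhat(Q)^{r+\e}$. From~\cite{DH} one
gets an exponent depending on~$E$ and on the heights of its generators.
Our second theorem gives an exponent that depends only on the rank and
is linear in it.

\begin{theorem}
\label{theorem:intro:Siegel}
Let $E/\QQ$ be an elliptic curve of rank~$r$ given by a Weierstrass
equation, and let $\e>0$. Then all nontorsion $Q\in E(\QQ)$ satisfy
\[
  |x(Q)|\ll_{E,\e}\begin{cases}
    \hhat(Q)^{r+1+\e}&\text{if $E$ has CM,}\\
    \hhat(Q)^{2r+2+\e}&\text{in general.}
  \end{cases}
\]
\end{theorem}

Both results follow from Theorem~\ref{theorem:main}, which bounds linear
forms in elliptic logarithms over any number field. We do not reach
Lang's exponent, and the implied constants are not effective.

The proof uses the interpolation determinants with separated weights
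introduced by OpenAI~\cite{OAI} to show that~$\pi$ has irrationality
exponent~$2$. That method has been applied to logarithms of rational
numbers by Liu, Jiang and Zhang~\cite{LJZ}, to linear forms in such
logarithms by G.~Chudnovsky~\cite{Ch1,Ch2}, and to CM periods by
D.~and G.~Chudnovsky~\cite{CC}. We take from~\cite{OAI}, as presented
in~\cite{LJZ}, the plan of deducing interpolation from an inequality for
curves, and the way of estimating the determinant. We take
from~\cite{Ch1,Ch2} the idea of using the small linear forms as slopes of
the jets. Two points are handled differently on a power of an elliptic
curve. Derivatives of sections are controlled by addition laws, as in
the zero estimates of~\cite{Phil}. The induction on subtori
in~\cite{Ch2} is replaced by the fact, which goes back to
Lazarsfeld~\cite{Laz1}, that a curve on an abelian variety without short
periods has small multiplicity compared with its degree.

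%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on elliptic divisibility sequences}
\label{section:prelim}

We need two known results about EDS.

\begin{theorem}
\label{theorem:known}
Let $(W_n)$ be a nondegenerate EDS attached to~$(E,P)$.
\begin{enumerate}
\item[(a)] There is a uniformization $\CC/\Lambda\cong E(\CC)$, and
a number~$z$ mapping to~$P$, such that $W_n=\sigma(nz)/\sigma(z)^{n^2}$,
where~$\sigma$ is the Weierstrass function of~$\Lambda$.
\item[(b)] There is an irrational number~$\beta$ such that, after
multiplying~$W_n$ by~$(-1)^{n-1}$ if necessary, either
$\sign(W_n)=(-1)^{\lfloor n\beta\rfloor}$ for all~$n\ge1$, or
\[
  \sign(W_{2j})=(-1)^{\lfloor2j\beta\rfloor+j},\quad
  \sign(W_{2j-1})=(-1)^{j-1}\qquad(j\ge1).
\]
Under a Lie group isomorphism of the identity component of~$E(\RR)$
with~$\RR/\ZZ$, the point~$2P$ corresponds to~$\pm2\beta$.
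\end{enumerate}
\end{theorem}

\begin{proof}
For~(a) see~\cite[Theorems~12.1 and~19.1]{Ward}. Part~(b)
is~\cite[Theorem~4]{SS}. There $E(\RR)\cong\RR^*/q^\ZZ$ with
$P\leftrightarrow u$, and~$\beta$ is $\log_q|u|$ if $q>0$ and
$\log_{q^2}|u|$ if $q<0$. This gives the last assertion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Elliptic functions and local expansions}
\label{section:local}

Let $k\subset\CC$ be a number field. For a place~$v$ of~$k$,
let~$|\cdot|_v$ extend a standard absolute value of~$\QQ$, and put
$n_v=[k_v:\QQ_v]/[k:\QQ]$. Let~$v_0$ be the place given by the
inclusion in~$\CC$ and put $d=1/n_{v_0}$. Thus $d=1$ if~$k$ is~$\QQ$ or
imaginary quadratic. We write~$\|\cdot\|$ for the maximum norm.

Let $E\subset\PP^2$ be the elliptic curve $y^2=x^3+a_4x+a_6$, with
$a_4,a_6$ integers of~$k$. Let~$\Lambda$ be the period lattice
of~$dx/2y$. The exponential map $\exp_E:\CC\to E(\CC)$ is given by
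\[
  \Theta(z)=\sigma(z)^3\bigl(\wp(z),\tfrac12\wp'(z),1\bigr),
\]
a triple of entire functions with no common zero. The quasiperiodicity
of~$\sigma$ gives
\begin{equation}
  \label{equation:theta}
  \bigl|\log\|\Theta(z)\|\bigr|\ll1+|z|^2.
\end{equation}

In terms of the parameter $\tau=-x/y$, a point near~$O$ has coordinates
$Q(\tau)=(\tau,-1,\tau^3+\cdots)$ and logarithm
\[
  \lambda(\tau)=\tau+\sum_{l\ge2}\frac{\lambda_l}{l}\tau^l .
\]
The~$\lambda_l$ and the coefficients of~$Q(\tau)$ are integers
of~$k$~\cite[IV.1, IV.5]{AEC}. Fix $0<r_0<1$ such that these series
converge absolutely for $|\tau|\le r_0$ at every archimedean place.

By~\cite{BL} there is a finite set of \emph{addition laws} on~$E$.
These are triples of forms of bidegree~$(2,2)$ with integral
coefficients. At any pair of points, each triple either vanishes or
represents the sum, and at least one triple does not vanish.

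For $R\in E(k)$, choose homogeneous coordinates in~$k$, again
denoted~$R$, and an addition law that does not vanish at~$(R,O)$.
Evaluating it at~$(R,Q(\tau))$ gives a triple
$\phi_R(\tau)\in k[[\tau]]^3$ that represents $R+Q(\tau)$ and has
$\phi_R(0)\ne0$. At a finite place~$v$, its coefficients have absolute
value at most~$\|R\|_v^2$. At an archimedean place,
\begin{equation}
  \label{equation:phi}
  \|\phi_R(\tau)\|_v\ll_E\|R\|_v^2\qquad\text{for $|\tau|\le r_0$.}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Interpolation on powers of an elliptic curve}
\label{section:interpolation}

In this section we work over~$\CC$. Fix positive integers $g,m,K$,
positive rational numbers $\theta,\eta,\e$, and a finite set
$\Sigma\subset E^g$, such that
\begin{equation}
  \label{equation:data}
  \begin{gathered}
  (1+\e)\theta\le1,\qquad \e K^2\ge3g(m+g),\\
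  (1+2\e)^{m+g}\,|\Sigma|\,K^{2g}\theta^m<1.
  \end{gathered}
\end{equation}
Let $G=E^g\times\CC^m$, with coordinates $X_1,\dots,X_m$ on the second
factor and projection $\pr:G\to E^g$. Let~$\Lcal$ be the external
product of~$g$ copies of~$\Ocal_E(3O)$.

Let $w=(w_1,\dots,w_m)$ be a vector of positive integers. When
\[
  L=\eta H/K^2
\]
is a positive integer, let~$V_H$ be the space of polynomials
$\sum_{w\cdot\alpha\le H}F_\alpha X^\alpha$ whose coefficients are
sections of~$\Lcal^L$. Since plane cubics are projectively normal,
$V_H$ is spanned by the products~$MX^\alpha$ in which~$M$ is a monomial
of degree~$L$ in the coordinates of each factor~$E$.

Let $b_1,\dots,b_m\in\ZZ^g$ be nonzero. They define homomorphisms
$[b_i]:E^g\to E$ and linear forms
\[
  \ell_i(t)=b_i\cdot t/\|b_i\|\qquad(t\in\CC^g).
\]
We call the points of $\Sigma\times\{0\}$ \emph{centers}. Near the
center~$(R,0)$ we write a point of~$G$ as $(R+\exp_E(t),X)$ and use the
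coordinates
\[
  t_j\ \text{ of weight }1/\eta,\qquad
  \xi_i=X_i-\ell_i(t)\ \text{ of weight }w_i/\theta.
\]
Let~$J_H$ be the quotient of~$\CC[[t,\xi]]$ by the monomials of weight at
least~$H$. Trivializing~$\Lcal$ near each center gives a map
\begin{equation}
  \label{equation:jetmap}
  V_H\longrightarrow\bigoplus_{R\in\Sigma}J_H .
\end{equation}

\begin{proposition}
\label{proposition:interpolation}
There are constants $C_1,C_2$, depending only on~$E$ and the data
in~\eqref{equation:data}, with the following property. Suppose that for
every~$i$,
\begin{enumerate}
\item[(i)] $w_i>C_1w_1\cdots w_{i-1}$,
\item[(ii)] $[b_i]$ is injective on~$\Sigma$,
\item[(iii)] $b_i\cdot\omega\ne0$ for each nonzero $\omega\in\Lambda^g$
of Euclidean length at most~$C_2$.
\end{enumerate}
Then~\eqref{equation:jetmap} is surjective for all large multiples~$H$
of some positive integer.
\end{proposition}

The proposition rests on an inequality for curves. Let $C\subset G$ be
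an irreducible algebraic curve with smooth projective
model~$\tilde C$. Define its \emph{degree} and its \emph{contact} by
\begin{align*}
  D(C)&=\frac{\eta}{K^2}\deg_{\tilde C}(\pr^*\Lcal)
    +\sum_{x\in\tilde C}\max_i\Bigl\{0,-\frac{\ord_xX_i}{w_i}\Bigr\},\\
  I(C)&=\sum_{x\text{ over a center}}
    \min_{i,j}\Bigl\{\eta\ord_xt_j,\ \frac{\theta\ord_x\xi_i}{w_i}\Bigr\}.
\end{align*}

\begin{lemma}
\label{lemma:curve}
For suitable $C_1$ and~$C_2$, conditions \textup{(i)--(iii)} imply that
$D(C)\ge(1+\e)I(C)$ for every~$C$.
\end{lemma}

\begin{proof}
Suppose that $D(C)<(1+\e)I(C)$.

\medskip\noindent\textbf{Step I}: \emph{An auxiliary section.}
As $H\to\infty$ we have
\begin{equation}
  \label{equation:dims}
  \dim V_H\sim\frac{(3\eta/K^2)^gH^{m+g}}{m!\,w_1\cdots w_m},\qquad
  \dim J_H\sim\frac{\eta^g\theta^mH^{m+g}}{(m+g)!\,w_1\cdots w_m}.
\end{equation}
By~\eqref{equation:data}, for some large~$H$ there is a nonzero
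$F\in V_H$ of weighted order at least $(1+2\e)H$ at every center.

The partial derivatives in the coordinates~$(t,\xi)$ extend to
commuting invariant vector fields on~$G$, the same for every center. We
call them the \emph{frame}. The field dual to~$\xi_i$
is~$\partial/\partial X_i$. Give each frame field the weight of its
coordinate, and write~$\partial^\gamma$ for a monomial in the frame. For
$a\ge0$, let~$\Ical_a$ be the ideal sheaf generated locally by
the~$\partial^\gamma F$ of weight at most~$a$. By the Leibniz rule it
does not depend on how~$\Lcal$ is trivialized.

We claim that~$\Ical_{\e H}$ vanishes on~$C$. If not, take~$\gamma$ of
least weight such that $\partial^\gamma F$ is not identically zero
on~$C$. All derivatives of smaller weight vanish on~$C$, so
$\partial^\gamma F$ defines a meromorphic section of~$\pr^*\Lcal^L$
on~$\tilde C$. Locally over~$E^g$ it is a combination of
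the~$X^\alpha$ with $w\cdot\alpha\le H$, with holomorphic coefficients.
Hence it has at most~$HD(C)$ zeros. But its weighted order at each center
is at least $(1+\e)H$, so it has at least $(1+\e)HI(C)$ zeros. This
contradiction proves the claim.

We also note that each~$\Ical_a$ is generated by global sections of
degree~$6L$ on each factor~$E$ and of degree at most~$H/w_i$ in~$X_i$.
Indeed, choose an addition law~$\Phi_j$ for each factor and expand
\[
  F\bigl(\Phi_1(R_1,\Theta(t_1)),\dots,\Phi_g(R_g,\Theta(t_g)),\,
     X+\ell(t)+\xi\bigr)
\]
in powers of~$(t,\xi)$. The coefficients are forms in $(R,X)\in G$ with
the stated degrees. Locally, the expression is the translate of~$F$
along the frame, multiplied by a holomorphic factor. This factor is a
unit if no~$\Phi_j$ vanishes at~$(R_j,O)$. So the coefficients of weight
at most~$a$, for all choices of the~$\Phi_j$, generate~$\Ical_a$.

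\medskip\noindent\textbf{Step II}: \emph{A multiplicity estimate.}
Put $a=\e H/(m+g)$. Choose irreducible components~$Z_l$ of the zero sets
of the~$\Ical_{la}$ so that
\[
  C\subset Z_{m+g}\subset\dots\subset Z_1\subset Z_0\ne G.
\]
By dimension, $Z_l=Z_{l+1}$ for some~$l$. Call this variety~$Z$,
let~$p$ be its codimension, and let~$x$ be a general point of~$Z$.

Let~$\Acal$ be any set of~$p$ of the $m+g$ factors of~$G$ whose tangent
lines span a complement to~$T_xZ$. Let~$\Bcal$ be any set of~$p$ frame
fields spanning a complement to~$T_xZ$. Let~$S$ be the slice through~$x$
on which only the factors in~$\Acal$ vary. Then~$x$ is an isolated zero
of~$\Ical_{la}|_S$. We estimate its length in two ways.

Flowing from~$Z$ along the fields in~$\Bcal$ gives local functions
$y_1,\dots,y_p$ that cut out~$Z$ and restrict to coordinates on~$S$. A
derivative of weight at most~$a$ of an element of~$\Ical_{la}$ lies
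in~$\Ical_{(l+1)a}$, so it vanishes on~$Z$. Thus~$\Ical_{la}$ lies in the
ideal generated by the monomials in~$y$ of weight greater than~$a$, and
the length is at least
\[
  \prod_{\partial\in\Bcal}\frac{a}{p\cdot\operatorname{weight}(\partial)}.
\]

For an upper bound, compactify~$S$ to a product of copies of~$E$
and~$\PP^1$. The generators from Step~I are sections of a globally
generated line bundle on this product, and~$p$ general linear
combinations of them still have an isolated zero at~$x$. By B\'ezout's
inequality~\cite[\S12.2]{Fulton}, the length is at most~$p!$ times the
product of the degrees, $6L$ or~$H/w_i$, belonging to~$\Acal$.

Both bounds are homogeneous of degree~$p$ in~$H$. Comparing them gives
\begin{equation}
  \label{equation:compare}
  \prod_{i\,:\,X_i\in\Acal}w_i\le
  C_1\prod_{i\,:\,\partial/\partial X_i\in\Bcal}w_i ,
\end{equation}
with~$C_1$ depending only on the data in~\eqref{equation:data}. This is
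our choice of~$C_1$.

\medskip\noindent\textbf{Step III}:
\emph{Some $[b_i]\circ\pr$ is constant on~$Z$.}
Suppose first that every~$\partial/\partial X_i$ is tangent to~$Z$.
Then~$Z$ contains $\{R\}\times\CC^m$ for some~$R$. Since~$\Ical_a$
vanishes on~$Z$, the function $F(R+\exp_E(t),X+\ell(t))$ has order
greater than~$\eta a$ in~$t$, identically in~$X$. Replacing~$X$ by
$X-\ell(t)$ shows that every coefficient~$F_\alpha$ has order greater
than $\eta a\ge3gL$ at~$R$. However, $H^0(E,\Ocal(3LO))$ has a basis
with distinct orders of vanishing, all at most~$3L$, at any given point.
Taking products of these bases, we see that a nonzero section
of~$\Lcal^L$ has order at most~$3gL$. Hence $F=0$, a contradiction.

So there is a largest~$i$ for which~$\partial/\partial X_i$ is not
tangent to~$Z$. Choose~$\Acal$ to contain~$X_i$. No~$\Bcal$ can
contain~$\partial/\partial X_{i'}$ with $i'>i$, so~(i)
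and~\eqref{equation:compare} force every~$\Bcal$ to
contain~$\partial/\partial X_i$. The other frame fields therefore fail
to span modulo~$T_xZ$. They span the hyperplane $d\xi_i=0$, which must
then contain~$T_xZ$. Thus
\[
  dX_i=\ell_i(dt)\qquad\text{on $Z$.}
\]
The right side is holomorphic on a smooth projective model of~$Z$.
So~$X_i$ has no poles there and is constant. Then $\ell_i(dt)=0$ on~$Z$,
and $[b_i]\circ\pr$ is constant on~$Z$.

\medskip\noindent\textbf{Step IV}: \emph{Conclusion.}
By Step~III and~(ii), the curve~$C$ meets only one center, say~$(R,0)$.

If~$\pr(C)$ is a point, then some~$X_{i'}$ is nonconstant on~$C$ and
equals~$\xi_{i'}$ near the center. It has at least $w_{i'}I(C)/\theta$
zeros and at most~$w_{i'}D(C)$ poles. Hence
$D(C)\ge I(C)/\theta\ge(1+\e)I(C)$, contrary to assumption.

Otherwise let~$\mu$ be the multiplicity at~$R$ of the
cycle~$\pr_*\tilde C$, so that $I(C)\le\eta\mu$. This cycle lies in a
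coset of the identity component of~$\ker[b_i]$. By~(iii), the open
Euclidean ball of radius~$C_2/2$ in the hyperplane $b_i\cdot t=0$ embeds
in that coset with center~$R$. By Lelong's inequality, the cycle has area
at least $\pi(C_2/2)^2\mu$. Its degree with respect to~$\Lcal$ is its
area times $3/\operatorname{area}(\CC/\Lambda)$. We choose~$C_2$ with
\[
  3\pi(C_2/2)^2\ge(1+\e)K^2\operatorname{area}(\CC/\Lambda).
\]
Then $D(C)\ge(1+\e)\eta\mu\ge(1+\e)I(C)$, which is again a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:interpolation}]
Choose an integer~$H_0\ge1$ for which $\eta H_0/K^2$, $H_0/w_i$ and
$\theta H_0/w_i$ are all integers. Embed~$\CC^m$ in projective space by
the monomials~$X^\alpha$ with $w\cdot\alpha\le H_0$, and let~$Y$ be the
closure. The bundle
\[
  \Mcal=\Lcal^{\eta H_0/K^2}\boxtimes\Ocal_Y(1)
\]
is ample on $E^g\times Y$. It has degree~$H_0D(C)$ on the closure of a
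curve $C\subset G$.

Let~$\Jcal$ be the ideal sheaf that is trivial away from the centers and
is generated at each center by the~$t_j^{\eta H_0}$ and
the~$\xi_i^{\theta H_0/w_i}$. It is algebraic because it has finite
colength. Blow up~$\Jcal$, let~$\Ecal$ be the exceptional divisor, and
write~$\Mcal$ also for the pullback.

The strict transform of~$C$ has intersection number~$H_0I(C)$
with~$\Ecal$. Curves at infinity miss~$\Ecal$, and~$-\Ecal$ is positive on
contracted curves. So $\Mcal-(1+\e)\Ecal$ is nef by
Lemma~\ref{lemma:curve}. Since $\Mcal-\e'\Ecal$ is ample for small
$\e'>0$, the convex combination $\Mcal-\Ecal$ is
ample~\cite[Corollary~1.4.10]{Laz2}.

For large~$l$, the cohomology of $l(\Mcal-\Ecal)$ equals that of
$\Mcal^l\otimes\Jcal^l$~\cite[Lemma~5.4.24]{Laz2}. Serre vanishing then
shows that the sections of~$\Mcal^l$ surject onto all jets
modulo~$\Jcal^l$. For large~$l$ these sections lie in~$V_{lH_0}$, and
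every element of~$\Jcal^l$ has weighted order at least~$lH_0$ at the
centers. This proves the proposition with $H=lH_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Linear forms in elliptic logarithms}

We return to the notation of Section~\ref{section:local}. Regard the
ring $\End_k(E)$ of endomorphisms defined over~$k$ as a subring
of~$\CC$, and let $\rho\in\{1,2\}$ be its rank.

\begin{theorem}
\label{theorem:main}
Let $z_1,\dots,z_g\in\CC$ be linearly independent over~$\QQ$, and suppose
that each $P_j=\exp_E(z_j)$ lies in~$E(k)$. If
\[
  \nu>d\Bigl(1+\frac{2g}{\rho}\Bigr),
\]
then only finitely many nonzero $b\in\ZZ^g$ satisfy
\begin{equation}
  \label{equation:small}
  |b\cdot z|<\|b\|^{1-\nu}.
\end{equation}
\end{theorem}

\begin{remark}
\label{remark:overQ}
The~$z_j$ may be periods. For a curve and points defined over~$\QQ$,
the theorem gives $|b\cdot z|\gg\|b\|^{-2g-\e}$. If the curve has CM, we
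may take~$k$ to be the CM field. Then $d=1$ and $\rho=2$, so
$|b\cdot z|\gg\|b\|^{-g-\e}$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We use induction on~$g$, the case $g=1$ being trivial. On the integer
points of a rational hyperplane, $b\cdot z$ is a linear form in $g-1$
independent elliptic logarithms. The inductive hypothesis, applied with a
slightly smaller~$\nu$, shows that each rational hyperplane contains
only finitely many solutions of~\eqref{equation:small}.

Suppose that there are infinitely many solutions. Below, $c$ denotes
positive constants that depend only on $E$, $k$, $z$ and~$\nu$.

\medskip\noindent\textbf{Step I}: \emph{Choice of parameters.}
We have
\[
  \lim_{\theta\to1}\frac{\theta^{2g/(2g+\rho)}-\theta}{1-\theta}
  =\frac{\rho}{2g+\rho}>\frac d\nu .
\]
So there are a rational $\theta\in(\frac12,1)$ and a real~$A$ with
$\theta<A<\theta^{2g/(2g+\rho)}$ and
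\begin{equation}
  \label{equation:gap}
  \Gamma:=\frac\nu d(A-\theta)-(1-\theta)>0.
\end{equation}
Choose $\chi>1$ with $A/\theta<\chi^\rho$ and $\chi^{2g+\rho}\theta<1$.
Then choose a rational $\e>0$ with $(1+2\e)\chi^{2g+\rho}\theta<1$. Let
$\eta\in(0,1)$ be a rational number, small in terms of~$\Gamma$ and the
constants~$c$.

Put $P=(P_1,\dots,P_g)$ and
\[
  K=\lceil\chi^m\rceil,\qquad
  \Sigma=\{sP:s\in\End_k(E),\ |s|\le K\}.
\]
If~$b$ is a large solution, then $b\cdot z$ is small and nonzero. As
$E(k)$ has finite torsion, the point $[b](P)$ then has infinite order. So
the points~$sP$ are distinct, $[b]$ is injective on~$\Sigma$, and
$|\Sigma|\asymp K^\rho$. We may therefore fix~$m$ so large
that~\eqref{equation:data} holds and
\begin{equation}
  \label{equation:few}
  \Bigl(\frac{2\nu(m+g)}{\eta}\Bigr)^g
  \frac{(A/\theta)^m}{|\Sigma|}<\eta .
\end{equation}

Condition~(iii) of Proposition~\ref{proposition:interpolation} fails
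only on finitely many rational hyperplanes, hence for only finitely many
solutions. So we can choose solutions $b_1,\dots,b_m$ in succession
such that, with
\[
  B_i=\|b_i\|\qquad\text{and}\qquad w_i=\lceil\log B_i\rceil,
\]
conditions (i)--(iii) hold and every $w_i\ge K/\eta$. It follows that
\begin{equation}
  \label{equation:sizes}
  |\ell_i(z)|\le e^{\nu}e^{-\nu w_i},\qquad
  |\alpha|\le\eta H/K\quad\text{whenever $w\cdot\alpha\le H$.}
\end{equation}
Here $|\alpha|=\sum\alpha_i$. From now on only~$H$ varies. It tends to
infinity through the values supplied by
Proposition~\ref{proposition:interpolation}.

\medskip\noindent\textbf{Step II}: \emph{The determinant.}
Let~$\lambda^{(i)}$ be the sum of the terms of~$\lambda$ of degree at most
$T_i=\lfloor\eta w_i/\theta\rfloor$, applied coordinatewise to
$\tau=(\tau_1,\dots,\tau_g)$. At each center define
coordinates~$(\tau,\xi')$ by
\[
  t_j=\lambda(\tau_j),\qquad X_i=\xi_i'+\ell_i(\lambda^{(i)}(\tau)).
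\]
Each new coordinate differs from the corresponding old one by terms of
strictly greater weight. This change of coordinates therefore acts
on~$J_H$ with determinant~$1$.

Form a matrix whose columns are indexed by the monomials
$MX^\alpha\in V_H$, and whose rows are indexed by the triples
$(s,\gamma,\delta)$ with
\[
  s\in\End_k(E),\quad|s|\le K,\qquad
  |\gamma|/\eta+w\cdot\delta/\theta<H.
\]
The entry is the coefficient of~$\tau^\gamma\xi'^{\,\delta}$ in
\begin{equation}
  \label{equation:entry}
  M\bigl(\phi_{sP_1}(\tau_1),\dots,\phi_{sP_g}(\tau_g)\bigr)
  \prod_{i=1}^m\bigl(\xi_i'+\ell_i(\lambda^{(i)}(\tau))\bigr)^{\alpha_i}.
\end{equation}
This matrix represents~\eqref{equation:jetmap}. So it has a nonzero
minor $\Delta\in k$ that uses all the rows. Let~$N$ be the number of
rows, so that $\log N=o(H)$, and put
\[
  \bar w=\frac1{NH}\sum_{\text{rows}}w\cdot\delta\le\theta,\qquad
  U_v=2L\sum_{\text{rows}}\sum_{j=1}^g\log\|sP_j\|_v .
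\]
Since $\hhat(sP_j)=|s|^2\hhat(P_j)$ and $LK^2=\eta H$, we have
\begin{equation}
  \label{equation:U}
  \sum_vn_vU_v\le c\eta NH.
\end{equation}

\medskip\noindent\textbf{Step III}: \emph{The places other than~$v_0$.}
Put $D_i=\lcm(1,\dots,T_i)\le4^{T_i}$, so that $D_i\lambda^{(i)}$ has
integral coefficients. Multiply each column
by~$\prod_i(B_iD_i)^{\alpha_i}$ and divide each row
by~$\prod_iB_i^{\delta_i}$. An entry is zero unless $\alpha_i\ge\delta_i$
for all~$i$, and then it involves~$\ell_i$ to the power
$\alpha_i-\delta_i$. So at a finite place the new entries have absolute
value at most $\prod_j\|sP_j\|_v^{2L}$.

We have multiplied~$\Delta$ by a positive rational number. Since
$\sum_i\alpha_iT_i\le2\eta H$, the logarithm of this number is at most
$(1-\bar w+c\eta)NH$. Hence
\begin{equation}
  \label{equation:finite}
  \sum_{v\nmid\infty}n_v\bigl(\log|\Delta|_v-U_v\bigr)
  \le(1-\bar w+c\eta)NH.
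\end{equation}

At an archimedean place, apply Cauchy's inequality
to~\eqref{equation:entry} on $|\tau_j|=r_0$, $|\xi'_i|=1$. The
coefficients of~$\ell_i$ are rational numbers in~$[-1,1]$, and $L$,
$|\alpha|$ and~$|\gamma|$ are at most~$\eta H$. So~\eqref{equation:phi}
gives
\begin{equation}
  \label{equation:arch}
  \log|\Delta|_v-U_v\le\bigl(c\eta+o(1)\bigr)NH.
\end{equation}

\medskip\noindent\textbf{Step IV}: \emph{The place~$v_0$.}
We go back to the coordinates~$(t,\xi)$. The triple
$\phi_{sP_j}(\tau_j)$ is $\Theta(sz_j+t_j)$ times a unit power series.
By~\eqref{equation:theta} and~\eqref{equation:phi}, the constant term of
this unit has absolute value at most $e^{cK^2}\|sP_j\|_{v_0}^2$.
Multiplication by a unit is triangular on~$J_H$. Therefore
\begin{equation}
  \label{equation:change}
  \log|\Delta|_{v_0}-U_{v_0}\le\log|\Delta'|+c\eta NH,
\end{equation}
where~$\Delta'$ is the determinant of the coefficients
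of~$t^\gamma\xi^\delta$ in
\[
  f\bigl(sz+t,\ \xi-s\ell(z)\bigr),\qquad
  f(\zeta,y)=M\bigl(\Theta(\zeta_1),\dots,\Theta(\zeta_g)\bigr)
     \bigl(y+\ell(\zeta)\bigr)^\alpha.
\]
The entire function~$f$ depends only on the column.

Put $r_1=1+K\|z\|$. By~\eqref{equation:theta}
and~\eqref{equation:sizes}, we have $|f|\le e^{c\eta H}$ for
$\|\zeta\|\le er_1$ and $\|y\|\le1$. So the coefficient
of~$\zeta^{\gamma'}y^{\delta'}$ in~$f$ has absolute value at most
\[
  e^{c\eta H}(er_1)^{-|\gamma'|},
\]
and it is zero unless $w\cdot\delta'\le H$. We consider only monomials
satisfying this last condition. Next apply Cauchy's inequality on
$|t_j|=1$, $|\xi_i|=e^{-\nu w_i}$, and use~\eqref{equation:sizes}. We
find that the coefficient of~$t^\gamma\xi^\delta$ in
$(sz+t)^{\gamma'}(\xi-s\ell(z))^{\delta'}$ has absolute value at most
\[
  e^{c\eta H}\,r_1^{|\gamma'|}\,e^{\nu w\cdot\delta-\nu w\cdot\delta'}.
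\]

Expand each row of~$\Delta'$ as a sum over the
monomials~$\zeta^{\gamma'}y^{\delta'}$. A term in which two rows use the
same monomial has two proportional rows, and so vanishes. Hence
\begin{equation}
  \label{equation:expand}
  |\Delta'|\le N!\,e^{(\nu\bar w+c\eta)NH}
  \sum\prod_{l=1}^Ne^{-|\gamma'_l|-\nu w\cdot\delta'_l},
\end{equation}
where the sum is over $N$-tuples of \emph{distinct}
pairs~$(\gamma'_l,\delta'_l)$.

Call a pair \emph{low} if $|\gamma'|\le2\nu H$ and $w\cdot\delta'\le AH$.
The number of low pairs is at most
\[
  (1+o(1))\frac{(2\nu H)^g(AH)^m}{m!\,w_1\cdots w_m}.
\]
By~\eqref{equation:dims} and~\eqref{equation:few}, this is less
than~$\eta N$ for large~$H$. Every other pair satisfies
$\frac12|\gamma'|+\nu w\cdot\delta'>\nu AH$. So the sum
in~\eqref{equation:expand} is at most
\[
  e^{-(1-\eta)\nu ANH}
  \Bigl(\sum_{\gamma',\delta'}e^{-|\gamma'|/2}\Bigr)^N,
\]
and the inner sum is~$O(H^m)$. With~\eqref{equation:change} this gives
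\begin{equation}
  \label{equation:vzero}
  \log|\Delta|_{v_0}-U_{v_0}
  \le\bigl(\nu(\bar w-A)+c\eta+o(1)\bigr)NH.
\end{equation}

\medskip\noindent\textbf{Step V}: \emph{The product formula.}
Since $\Delta\ne0$, we have $\sum_vn_v\log|\Delta|_v=0$. Insert
\eqref{equation:U}, \eqref{equation:finite} and~\eqref{equation:vzero},
and use~\eqref{equation:arch} at the remaining places. Dividing by~$NH$
yields
\[
  0\le1-\bar w+\frac\nu d(\bar w-A)+c\eta+o(1).
\]
As $\nu>d$ and $\bar w\le\theta$, the right side is at most
$-\Gamma+c\eta+o(1)$. Neither~$\Gamma$ nor~$c$ depends on~$\eta$, so we
could have taken $\eta<\Gamma/c$ in Step~I. Letting $H\to\infty$ gives a
contradiction, which proves the theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Numerical examples}

\begin{example}
For the sequence beginning $1,1,-1,1$, the value of~$\beta$ computed
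in~\cite{SS} has continued fraction
\[
  \beta=[0;3,4,1,1,5,2,168,\dots].
\]
The convergent $109/351$ differs from~$\beta$ by about
$4.8\times10^{-8}\approx351^{-2.9}$. The curve does not have CM.
Theorem~\ref{theorem:intro:EDS} says that only finitely many convergents
attain any fixed exponent greater than~$5$, and that
$\frac12N+O(N^{3/4+\e})$ of the first~$N$ terms are positive.
\end{example}

\begin{example}
The point $(3,5)$ on the CM curve $y^2=x^3-2$ gives the sequence beginning
$1,10,171,-7660$. Its rotation number has irrationality exponent at
most~$3$, and $\frac12N+O(N^{1/2+\e})$ of its first~$N$ terms are
positive.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Elliptic divisibility sequences and Siegel's theorem}

We now deduce the two theorems of the introduction. Changing the
Weierstrass equation over~$\QQ$ rescales the logarithms and changes~$x$
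by an affine map, so we may use the model of
Section~\ref{section:local}. Let~$\omega$ generate $\Lambda\cap\RR$.
Then~$\exp_E$ identifies $\RR/\omega\ZZ$ with the identity component
of~$E(\RR)$.

\begin{proof}[Proof of Theorem~\ref{theorem:intro:EDS}]
(a) By Theorem~\ref{theorem:known}(b), we have
$\exp_E(2\beta\omega)=\pm2P$. Apply Remark~\ref{remark:overQ} with $g=2$
to the logarithms~$2\omega$ and~$2\beta\omega$. It gives
$|n\beta-p|\gg n^{-\kappa-\e}$ when $|n\beta-p|\le1$, which is the only
case that needs proof.

(b) By Theorem~\ref{theorem:known}(b), the sum is, up to sign and a
bounded error, of the form
\[
  \sum_{j\le N'}(-1)^{\lfloor j\beta'\rfloor}
  \qquad\text{with $N'\le N$ and $\beta'\in\{\beta,\ \beta+1,\ 2\beta+1\}$.}
\]
Its absolute value is at most~$2N'$ times the discrepancy of the first~$N'$
multiples of~$\beta'/2$ modulo~$1$. By~(a), the distance
from~$n\beta'/2$ to the nearest integer is $\gg n^{-\kappa-\e}$ for every
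$\e>0$. The discrepancy is therefore $\ll N'^{\,-1/\kappa+\e}$
\cite[Chapter~2, Theorem~3.2]{KN}.

(c) The quasiperiodicity of~$\sigma$ gives a real quadratic form~$\psi$
on~$\CC$ such that $\varphi(z)=\log|\sigma(z)|-\psi(z)$ is
$\Lambda$-periodic. Since~$\sigma$ has simple zeros at the lattice
points and no others,
\[
  \varphi(z)=\log\operatorname{dist}(z,\Lambda)+O(1).
\]
With~$z$ as in Theorem~\ref{theorem:known}(a), we have
$\log|W_n|=\varphi(nz)-n^2\varphi(z)$. By~(a),
\[
  1\gg\operatorname{dist}(nz,\Lambda)
  \ge\tfrac12\operatorname{dist}(2nz,\Lambda)\gg n^{-\kappa-\e}.
\]
This proves~(c) with $h=-\varphi(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:intro:Siegel}]
Let $Q_1,\dots,Q_r$ be a basis of~$E(\QQ)$ modulo torsion, and let~$a$ be
an even positive integer that kills the torsion. Each~$aQ_j$ has a real
logarithm~$z_j$, and $\omega,z_1,\dots,z_r$ are linearly independent
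over~$\QQ$.

We may assume that~$|x(Q)|$ is large. Then $Q=\exp_E(t)$ with~$t$ real,
nonzero and $|t|\asymp|x(Q)|^{-1/2}$. Expressing~$aQ$ in terms of
the~$aQ_j$ gives
\[
  at=b_0\omega+b_1z_1+\dots+b_rz_r
\]
with integers~$b_j$. The canonical height is positive definite, so
$b_1,\dots,b_r$ are $O(\hhat(Q)^{1/2})$, and hence so is~$b_0$.
Remark~\ref{remark:overQ} with $g=r+1$ now gives
$|t|\gg\hhat(Q)^{-(r+1)-\e/2}$ in general, and
$|t|\gg\hhat(Q)^{-(r+1)/2-\e/2}$ if~$E$ has CM. Since
$|x(Q)|\ll|t|^{-2}$, the theorem follows.
\end{proof}

\end{document}
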